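\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fl{{\mathfrak l}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fc{{\mathfrak c}}
\def\fe{{\mathfrak e}}\def\ff{{\mathfrak f}}\def\fk{{\mathfrak k}}
\def\fm{{\mathfrak m}}\def\fr{{\mathfrak r}}\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}
\def\fsl{{\mathfrak{sl}}}\def\fgl{{\mathfrak{gl}}}
\def\fso{{\mathfrak{so}}}\def\fsp{{\mathfrak{sp}}}
\def\ind{{\rm ind}}\def\Ad{{\rm Ad}}\def\Hom{{\rm Hom}}
\def\quo{/\!\!/}
\def\hM{{\widehat M}}\def\hY{{\widehat Y}}

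\begin{document}
\sloppy

\title[The dual group of a Hamiltonian variety]
{On the little Weyl group and the metaplectic dual group of a Hamiltonian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near a closed orbit, every smooth affine Hamiltonian variety of a connected reductive group $G$ is described by a model variety, that is, by a Whittaker induction of a symplectic representation of a connected reductive subgroup. Let $M$ be a model variety of arbitrary corank, and let $\check G$ be the dual group of a covering of $G$, of arbitrary degree, which cancels the anomaly of $M$. We prove that the little Weyl group of $M$ is the Weyl group of a reductive subgroup $\check G_M\subset\check G$ commuting with the Arthur $SL_2$ of $M$. Once its roots are normalized, this subgroup is unique up to conjugation. This carries the theorem of F.~Knop and B.~Schalke over from cotangent bundles to Hamiltonian varieties without polarization, and from reductive groups to their coverings.
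\end{abstract}

\maketitle

Much of the equivariant geometry of a variety $X$ acted on by a connected reductive group $G$ is governed by its little Weyl group $W_X$. F.~Knop \cite{Kn1} defined this group through the moment map of $T^*X$. E.B.~Vinberg \cite{Vin} realized it, for quasiaffine $X$, as the Galois group of a rational covering of $T^*X$ by the cotangent bundle of the variety of horospheres, and V.S.~Zhgoon \cite{Zh} did so for every $X$. Later D.~Gaitsgory and D.~Nadler \cite{GN}, and Y.~Sakellaridis and A.~Venkatesh \cite{SV}, found evidence that $W_X$ is the Weyl group of a reductive subgroup of the Langlands dual of $G$. F.~Knop and B.~Schalke \cite{KS} proved that such a subgroup exists, and that it centralizes the principal $SL_2$ of the Levi subgroup dual to the one in the local structure theorem.

The definition of the little Weyl group uses only the moment map. It was extended to symplectic representations by F.~Knop \cite{Kn3} and to general Hamiltonian varieties by I.V.~Losev \cite{L2,L3}. The construction of the dual group, however, starts from the spherical roots of $X$, so it needs a polarization. D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, who formulate relative Langlands duality in terms of Hamiltonian varieties, point out that the dual group is missing in this generality \cite[\S4.1]{BZSV}. Duals have been computed case by case for anomaly-free multiplicity free representations \cite{MWZ} and for anomaly-free hyperspherical varieties of simple groups \cite{TWZ}.

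The aim of this paper is to construct the dual group for the model varieties $M=M_G(H,e,V)$ with connected $H$. They include all symplectic representations and, up to finite \'etale coverings, all hyperspherical varieties. By the symplectic slice theorem they describe every smooth affine Hamiltonian variety locally. We assume neither that $M$ is multiplicity free nor that it is anomaly-free. For anomalous $M$ the Langlands dual group may contain no subgroup of the required kind (Remark \ref{sharp}), and it has to be replaced by the dual group $\check G$ of a covering of $G$ \cite{FL,We}. We prove (Theorem \ref{main}) that {\it whenever the covering cancels the anomaly of $M$, the centralizer of the Arthur $SL_2$ in $\check G$ contains a connected reductive subgroup whose Cartan subalgebra is the Cartan space of $M$ and whose Weyl group is the little Weyl group of $M$}. The degree of the covering is arbitrary, so the result goes beyond \cite{KS} even for $T^*(G/H)$. We do not construct the dual Hamiltonian variety.

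As in \cite{SV,KS}, the subgroup is generated by three-dimensional subgroups attached to the simple reflections, and the difficulty is to verify the relations between them. We obtain these relations from the geometry of $M$, with no classification in rank two.

The paper is arranged as follows. In Section 1 we recall the results of I.V.~Losev and show that the Galois covering of $M\quo G$ has a single divisor over each hyperplane of the Cartan space. Section 2 introduces the anomaly and describes the image of the moment map. In Section 3 we determine the local structure of $M$ over a wall. Section 4 is the core of the paper: it shows that the difference of two simple roots cannot occur in the centralizer of the Arthur $SL_2$. The dual group is constructed in Section 5.

\vspace{2ex}
{\bf Notation and conventions.}
\vspace{1ex}

The ground field is $\C$, and Lie algebras are denoted by Gothic letters. We fix a maximal torus $T\subset G$ with character lattice $\Xi(T)$, root system $\Delta\subset\ft^*$ and Weyl group $W$. Coroots are regarded as linear functions on $\ft^*$. The trace form of a faithful representation identifies $\fg$ with $\fg^*$ and $\ft$ with $\ft^*$. We write $\xi=\xi_s+\xi_n$ for the Jordan decomposition, and $[g*u]$ for the points of a homogeneous bundle $G*_HU$. Fundamental weights $\varpi_i$ are numbered as in Bourbaki. The {\it index} of an $SL_2$-module is half the sum of the squares of its weights, so $\ind\,\C^2=1$.

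A {\it level} is an invariant quadratic form $\kappa$ on $[\fg,\fg]$ that takes rational values on coroots. The level of a simple factor is the class in $\Q/\Z$ of $\kappa(\alpha^\vee)$, where $\alpha$ is a long root of that factor. Let $n_\alpha$ be the denominator of $\kappa(\alpha^\vee)$. We denote by $\check\fg$ the reductive Lie algebra with Cartan subalgebra $\ft^*$ and roots $n_\alpha\alpha^\vee$ ($\alpha\in\Delta$); its Weyl group is $W$. By $\check G$ we denote any connected reductive group with this Lie algebra whose cocharacter lattice spans $\Xi(T)\otimes\Q$. For $\kappa=0$ one may take the Langlands dual group. For $\kappa=Q/n$ one may take the dual group of the $n$-fold Brylinski--Deligne covering with quadratic form $Q$ \cite{FL,We}. A doubly laced factor of level $0$ is replaced in $\check\fg$ by its Langlands dual, while one of level $1/2$ keeps its type.

\section{Model varieties and their local structure}

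Let $H\subset G$ be a {\it connected} reductive subgroup, $(e,h,f)$ an $\fsl_2$-triple in $\fg^H$ (possibly zero), and $V$ a symplectic $H$-module with moment map $\mu_V$. The corresponding {\it model variety} \cite{L1}, \cite[\S2]{L3} is
$$M=M_G(H,e,V)=G*_HU,\qquad U=(\fg^f\cap\fh^\perp)\oplus V .$$
It has an invariant symplectic form $\omega$ with moment map
$$\mu[g*(x,v)]=\Ad(g)(e+x+\mu_V(v)).$$
We put $o=[1*0]$. The {\it dilations}
\begin{equation}\label{dil}
t\cdot[g*u]=[g\,t^h*t\circ u],\qquad t\circ(x,v)=(t^2\Ad(t^{-h})x,\ tv),\qquad t\in\C^\times,
\end{equation}
commute with $G$ and multiply $\omega$ and $\mu$ by $t^2$. They make $U$ and $Y=M\quo G=U\quo H$ into cones.

The group $W$ permutes the irreducible components of $M\times_{\ft^*/W}\ft^*$ transitively. Let $\hM$ be the normalization of one of them, and put $\hY=\hM\quo G$. We denote by $\psi$ the maps from $\hM$ and $\hY$ to $\ft^*$. The closure $\fa$ of their image is the {\it Cartan space}. The stabilizer of the chosen component acts on $\fa$ through the {\it little Weyl group} $W_M$, and $M=\hM/W_M$. Since $H$ is connected, $\hM=G*_H\widehat U$ for an irreducible normal cone $\widehat U$. In particular, $\hM$ has only one point over $o$, and $\hY$ is a normal cone. We put $r=\dim\fa$ and $L=Z_G(\fa)$.

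We shall use the following results of I.V.~Losev.

\begin{theorem}\label{losev}
{\rm (i)} {\rm(\cite[Thm.~1.2.7]{L2}, \cite[\S\S1,\,2.4]{L3})} The set $\fa$ is a rational linear subspace of $\ft^*$. The integral closure of $\mu^*\C[\fg]^G$ in $\C[Y]$ is $\C[\fa]^{W_M}$.

{\rm (ii)} {\rm(\cite[Thm.~1.1]{L3})} The map $\psi:\hM\to\fa$ is equidimensional.

{\rm (iii)} {\rm(\cite{L1}, \cite[\S2.3]{L3})} Let $m$ be a point with closed orbit in any smooth affine Hamiltonian $G$-variety. Put $\xi=\mu(m)_s$, $G'=Z_G(\xi)$, $H'=G_m^\circ$, $e'=\mu(m)_n$, and let $V'=(\fg m)^\angle/(\fg m\cap(\fg m)^\angle)$ be the symplectic normal space. Let $M'=M_{G'}(H',e',V')$, with moment map $\mu'$. Then a saturated analytic neighborhood of the orbit of $o$ in $G*_{G'}M'$ is an equivariant finite \'etale covering of a saturated neighborhood of $Gm$. The covering takes $o$ to $m$, and on $M'$ it pulls $\mu$ back to $\xi+\mu'$.
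\end{theorem}

Let $y\in\hY$ and $\xi=\psi(y)$. In the closed orbit of $\hM$ over $y$, choose a point $\widehat m$ whose image $m\in M$ satisfies $\mu(m)_s=\xi$. We call the variety $M'$ of (iii) the {\it local model} at $y$.

\begin{lemma}\label{local}
For a suitable choice of $\hM'$, the Cartan space of $M'$ is $\fa$, and $W_{M'}$ is the stabilizer of $\widehat m$ in $W_M$. There is a finite surjective map of analytic germs $(\hY',0)\to(\hY,y)$ which pulls $\psi$ back to $\xi+\psi'$.
\end{lemma}
\begin{proof}
The Weyl group $W'$ of $G'$ is the stabilizer of $\xi$ in $W$. Hence the branches of $M\times_{\ft^*/W}\ft^*$ at $(m,\xi)$ correspond $W'$-equivariantly to the branches of $M'\times_{\ft^*/W'}\ft^*$ at $(o,0)$. Each irreducible component of the latter variety has exactly one branch there. Choose the component corresponding to the branch $\widehat m$. The first two assertions follow. The covering of (iii) lifts to the normalizations, and passing to quotients by $G$ gives the last assertion.
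\end{proof}

Write $V'=V_0\oplus V''$, where $V_0=(V')^{H'}$. Then $M'=V_0\times M''$ with $M''=M_{G'}(H',e',V'')$, and therefore
\begin{equation}\label{V0}
\dim V_0=\dim Y-\dim Y''\leqslant\dim Y-r .
\end{equation}

\begin{lemma}\label{general}
Let $Z\subset\hY$ be an irreducible subvariety and $y\in Z$ a general point. Then $\dim Z\leqslant\dim\psi(Z)+\dim V_0$, and $\psi(Z)-\xi$ is orthogonal to $\fh'$.
\end{lemma}
\begin{proof}
The group $Z_G(\xi)$ and the numbers $\dim G_m$ and $\dim G\mu(m)$ are constant on a dense open subset of $Z$. A point of $Z$ close to $y$ is represented by a point $[1*(x,v)]\in M'$ with closed orbit. The constancy of $\dim G_m$ shows that $H'$ fixes $(x,v)$. So $v\in V_0$, and the value of $\mu$ is $\xi+e'+x$. Its semisimple part is central in $\fg'$. Its nilpotent part lies in the Slodowy slice at $e'$ and has an orbit of the same dimension as $e'$, so it equals $e'$. Thus $x$ is a central element orthogonal to $\fh'$, and the value of $\psi$ is $\xi+x$. Both assertions follow.
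\end{proof}

Taking $Z=\hY$ and using \eqref{V0}, we see that $\dim Y-r$ is an even number $2c$. Taking for $Z$ a component of a fiber, we see that the fibers of $\hY\to\fa$ have dimension $2c$. If $c=0$, this map of cones is finite, and Theorem \ref{losev}(i) gives $\hY=\fa$.

Now let $\fb\subset\fa$ be a linear subspace and $Z$ a component of $\psi^{-1}(\fb)\subset\hY$. Then $\dim Z\geqslant\dim\fb+2c$. So $Z$ dominates $\fb$, and $\dim V_0=2c$ at its general point. We call the corresponding variety $M''$ a {\it transverse model} along $\fb$ and denote it by $M_\fb$. It is a model variety of the group $G_\fb=Z_G(\fb)$, and
\begin{equation}\label{trans}
\hY''=\fa,\qquad \fb\perp\fh'.
\end{equation}

\begin{proposition}\label{irred}
For every hyperplane $\fb\subset\fa$ the set $\psi^{-1}(\fb)\subset\hY$ is irreducible.
\end{proposition}
\begin{proof}
This set is defined by one homogeneous equation in a normal cone. Suppose it is reducible. Apply Grothendieck's connectedness theorem \cite[XIII, Thm.~2.1]{SGA2} to the completed local ring of the vertex. It shows that two components meet along an irreducible subvariety $Z$ of codimension $2$ in $\hY$.

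At a general point $y\in Z$, Lemma \ref{general} gives $\dim V_0\geqslant 2c-1$. Since $V_0$ is symplectic, $\dim V_0=2c$, and so $\hY'=V_0\times\fa$. By Lemma \ref{local}, the germ of $\psi^{-1}(\fb)$ at $y$ is the image of the irreducible germ $V_0\times\fb$. This contradicts the choice of $y$.
\end{proof}

\section{The anomaly and the image of the moment map}

\begin{definition}
A level $\kappa$ {\it cancels the anomaly} of $M$ if for every $m\in M$ and every homomorphism $\iota:SL_2\to G_m$ we have
$$\tfrac12\,\ind\,T_mM\equiv\kappa\bigl(d\iota({\rm diag}(1,-1))\bigr)\pmod\Z .$$
\end{definition}

It is enough to check this at $o$, because $T_mM\cong T_oM$ as a $G_m$-module for $m=[1*u]$. For $\kappa=0$ this is the parity condition of \cite{BDFRT}, and it holds for all varieties that are anomaly-free in the sense of \cite{BZSV}. For $T^*(G/H)$ the condition says that $\kappa$ is integral on the coroots of $H$.

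The condition passes to local and transverse models. Indeed, $T_mM=T_oM'\oplus\fg/\fg'$, and $\fg/\fg'$ is the sum of a $G'$-module and its dual. {\it From now on we assume that $\kappa$ cancels the anomaly of $M$.}

By a {\it Weil module} of a reductive group we mean a direct sum, possibly zero, of the defining modules of pairwise distinct simple factors of type $\fsp_{2n}$, $n\geqslant1$. The connected center acts trivially on it.

We recall a construction of F.~Knop \cite{Kn3}. Decompose $V$ into an orthogonal sum of modules $R\oplus R^*$, with $R$ simple and isotropic, and of pairwise non-isomorphic simple symplectic modules. Call a summand {\it terminal} if it is a pair of characters or a Weil module. Let $V_1$ be a non-terminal summand. Let $\chi$ be the highest weight of $R$, or of $V_1$ if $V_1$ is simple; in the latter case $2\chi$ is not a root. Take a highest vector $v$ of weight $\chi$, and a lowest vector $v^-$ of weight $-\chi$ in $R^*$ or $V_1$ respectively. Then $\mu_V(v+v^-)$ is a nonzero multiple of $\chi$. The orbit of $v+v^-$ is closed by the Kempf--Ness criterion.

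\begin{lemma}\label{generic}
Suppose that $Z_G(\psi(y))=L$. Then the local model at $y$ has $e'=0$, $H'\supset[L,L]$ and $\fl\cap\fh'^\perp\subset\fa$. The module $V'$ is the sum of a Weil module and of characters lying in $\fa$.
\end{lemma}
\begin{proof}
The semisimple parts of all values of $\mu'$ lie in $\fa$, which is central in $\fl$. One such value is $e'+f'$, so $e'=0$. The space $\fl\cap\fh'^\perp$ consists of values of $\mu'$ and is spanned by semisimple elements. Hence it lies in $\fa$, and $H'\supset[L,L]$. By the construction above all summands of $V'$ are terminal. The characters occurring in $V'$ are again values of $\mu'$.
\end{proof}

\begin{corollary}
Each simple factor of $L$ has level $0$ or $1/2$, and those of level $1/2$ are symplectic. If $\mathcal O$ is the sum of the minimal nilpotent orbits of the latter factors, then $\overline{\mu(M)}=\overline{G(\fa+\mathcal O)}$.
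\end{corollary}
\begin{proof}
A long root subgroup $SL_2$ of a simple factor has index $1$ on $V'$ if that factor occurs in the Weil module, and index $0$ otherwise. Also, $\mu'(M')$ is dense in $\fa+\overline{\mathcal O}$.
\end{proof}

For $\kappa=0$ this is the description of the image known for cotangent bundles \cite{Kn1,Zh}.

\section{Walls}

Let $\check L\subset\check G$ be the centralizer of $\fa$. Fix a principal homomorphism $SL_2\to\check L$; we call it the {\it Arthur $SL_2$}. Let $\fr$ be its centralizer in $\check\fg$. This is a reductive algebra. The center $\fc$ of $\check\fl$ is a Cartan subalgebra of $\fr$, it contains $\fa$, and no root of $\fr$ vanishes on $\fa$. Every element of the Weyl group of $\fr$ is the restriction to $\fc$ of an element of $W$. By the {\it weight} of a root of $\fr$ we mean its restriction to $\fa$.

A hyperplane $\fb\subset\fa$ is a {\it wall} if $G_\fb\neq L$. The group $W_{M_\fb}$ is either trivial or generated by the orthogonal reflection in $\fb$. By Proposition \ref{irred} it depends only on $\fb$. The idea of detecting reflections by local models over walls is taken from \cite{L3}.

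\begin{proposition}\label{wall}
Let $\fb$ be a wall and $M_\fb=M_{G_\fb}(H',e',V'')$. One of the following holds.

{\rm (R)} $W_{M_\fb}\neq1$. There is a function $\sigma\in\fa^*$ with kernel $\fb$ such that the roots $\beta_1,\dots,\beta_k$ of $\fr$ of weight $\sigma$ are strongly orthogonal, $1\leqslant k\leqslant3$, and $\sigma^\vee:=\sum\beta_i^\vee$ lies in $\fa$. Every root of $\fr$ vanishing on $\fb$ has weight $\pm\sigma$ or $\pm\sigma/2$.

{\rm (U)} $W_{M_\fb}=1$, $e'=0$ and $\fh'=\fg_\fb\cap\fb^\perp$. Exactly one simple factor $S$ of $G_\fb$ is not contained in $L$. It has level $0$ and is $SL(R)$ or $Sp(R)$, and $V''$ is the sum of $R\oplus R^*$ and a Weil module on which $S$ acts trivially. The space $\fa$ is spanned by $\fb$ and a weight of $R$. If some root of $\fr$ vanishes on $\fb$, then $\dim R=2$.
\end{proposition}
\begin{proof}
We write $M=M_G(H,e,V)$ for $M_\fb$. By \eqref{trans}, $U=\fb\oplus U_1$ with $\dim U_1\quo H=1$. The subspace $\fb$ is central, and every element of $\fa\setminus\fb$ has centralizer $L$. Call a simple factor of $G$ {\it active} if it is not contained in $L$.

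In each case below we exhibit a point $m\in U$ with closed orbit such that $\lambda=\mu(m)$ is semisimple and not central. After conjugating the triple $(H,e,V)$ we have $\fa=\fb\oplus\C\lambda$, and Lemma \ref{generic} applies at $m$.

{\bf Case 1: $e\neq0$.} Take $m=(f,0)$. Then $G_m=H$, and $\lambda=e+f$ is conjugate to $h$. Let $\fg=\bigoplus\fg_j$ be the grading by $h$. The $\lambda$-fixed vectors in the nontrivial simple $\fsl_2$-submodules of $\fg$ lie in $\fl\cap\fh^\perp\cap[\fg,\fg]=\C\lambda$. Hence $\dim\fg_2=1$. So $e$ is a root vector, and its root is long unless the active factor is $G_2$.

We have $\fg^f\cong\fg_0\oplus\fg_1$ as $H$-modules. Up to trivial $[L,L]$-modules, therefore, $T_mM=\fg/\fl\oplus\fg_1\oplus V$. By Lemma \ref{generic}, $\fg_1$ is the sum of a Weil module and a trivial module. This leaves the types $A_1$, $A_2$, $C_n$ with a long root, and $G_2$ with a short root. Type $A_2$ is impossible, since every traceless characteristic polynomial occurs in $e+\fg_{-1}+\fg_{-2}$. In type $C_n$, $n\geqslant2$, the module $\fg_1$ is $\C^{2n-2}$, so the level is $1/2$.

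{\bf Case 2: $e=0$ and $H\not\supset[G,G]$.} Let $\bar\fh$ be the projection of $\fh$ to $[\fg,\fg]$, and $\fm=\fh^\perp\cap[\fg,\fg]$ its orthocomplement. Then $\fm\neq0$ and $\dim\fm\quo H=1$. So the compact form of $H$ is transitive on the unit sphere of the real form of $\fm$. By the classification of two-point homogeneous spaces \cite[\S8.12]{Wo} (see also \cite{Ak}), after removing common ideals the pair $([\fg,\fg],\bar\fh)$ is one of
\begin{gather*}
(\fso_{n+1},\fso_n),\quad(\fsl_{n+1},\fgl_n),\quad(\fsp_{2n},\fsp_2\oplus\fsp_{2n-2}),\\
(F_4,\fso_9),\quad(\fso_7,G_2),\quad(G_2,\fsl_3).
\end{gather*}
Take $m=(\lambda,0)$ with $\lambda$ on the sphere. The module $V$ is a summand of the symplectic normal space at $m$, and $\fa\perp\fh$. By Lemma \ref{generic}, $V$ is the sum of a Weil module and a trivial module for $H_\lambda^\circ$. Note that $T_oM$ and $V$ have indices of the same parity.

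For $(\fso_4,\fso_3)$, the Cartan subalgebra of $\fso_3$ is central in $\fh_\lambda$, so $\fso_3$ acts trivially on $V$. Hence the levels of the two active factors are opposite, and they have the same denominator.

We claim that a doubly laced active factor has level $0$. For $(\fsp_{2n},\fsp_2\oplus\fsp_{2n-2})$, $n\geqslant2$, one simple factor of $L$ is the diagonal in two long root subgroups $SL_2$ contained in $H$. If the level were not $0$, both subgroups would have odd index on $V$. The diagonal would then have index at least $2$, which is impossible for a Weil module. In the other doubly laced cases $\fh$ contains a subalgebra $\fsl_3$ generated by long roots of $\fg$, and symplectic $\fsl_3$-modules have even index.

{\bf Case 3: $H\supset[G,G]$.} Here $e=0$, $\fh^\perp=\fb$ and $U_1=V$. Since $\fa$ is not central, $V=V_1\oplus V_2$ with a non-terminal summand $V_1$. Take $m=v+v^-$ as in Section 2, so that $\lambda$ is proportional to $\chi$. Then $\fg_m\perp\fa$. As $\dim Y=r$, the symplectic normal space at $m$ has no nonconstant invariants, so it contains no characters. Hence its summand $V_2$ is a Weil module for $[L,L]$. The centralizer of $[L,L]$ in $Sp(V_2)$ is finite, so $\lambda$ annihilates $V_2$. Thus the active factors act trivially on $V_2$.

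Suppose that $V_1=R\oplus R^*$. The equality $\dim V_1\quo H=1$ implies that all symmetric powers of $R$ are simple. So $H$ is transitive on $\mathbb P(R)$, and the active factor is $SL(R)$ or $Sp(R)$. Its level is $0$, because $V_1$ has index $2$. The semisimple part of its moment map at $(u,u^*)\in R\oplus R^*$ is conjugate to a fixed multiple of $\langle u,u^*\rangle\varpi_1$. Hence $\psi$ is a single-valued function on $M$, and $W_M=1$. The Arthur nilpotent has Jordan type $(n-1,1)$ in $\fsl_n$ or $(2n-1,1,1)$ in $\fso_{2n+1}$. Its reductive centralizer is abelian unless $\dim R=2$. This is (U).

Suppose that $V_1$ is simple. Its algebra of invariants has dimension one, so $V_1$ is multiplicity free of rank one. By the classification \cite{Kn2} (see also \cite{SK}) it is one of
\begin{gather*}
(\fsl_2,S^3\C^2),\quad(\fsp_6,\Lambda^3_0\C^6),\quad(\fsl_6,\Lambda^3\C^6),\\
(\fso_{11},\C^{32}),\quad(\fso_{12},\C^{32}),\quad(E_7,\C^{56}),\\
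(\fsl_2\oplus\fso_n,\C^2\otimes\C^n),\quad(\fsl_2\oplus\fso_7,\C^2\otimes\C^8),\\
(\fsl_2\oplus G_2,\C^2\otimes\C^7),\quad(\fsp_{2n}\oplus\fso_3,\C^{2n}\otimes\C^3).
\end{gather*}
The levels are given by the indices of $V_1$. The level is $1/2$ for $\fsp_6$ on $\Lambda^3_0\C^6$ (index $5$), and for the first factor of a tensor product whose second factor has odd dimension. All other active factors have level $0$.

{\bf Verification of (R).} It remains to treat Cases 1, 2 and the last list. If $W_M$ were trivial, a linear function on $\fa$ with kernel $\fb$ would give an $H$-invariant of degree $2$ for the grading \eqref{dil} which does not vanish at $m$. But $m$ lies in $\C f$, $\fm$ or $V_1$, and these modules have no invariants of that degree. So $W_M\neq1$.

The table lists all active factors found above, up to diagram automorphisms, together with the direction of the component of $\lambda$.
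$$
\begin{array}{llll}
\text{factor}&\lambda&\text{level}&\text{Arthur nilpotent}\\ \hline
A_1&\varpi_1&\text{any}&0\\
A_n,\ n\geqslant2&\varpi_1+\varpi_n&\text{any}&(n-1,1,1)\text{ in }\fsl_{n+1}\\
A_5&\varpi_3&\text{any}&(3,3)\text{ in }\fsl_6\\
D_n,\ n\geqslant3&\varpi_1&\text{any}&(2n-3,1,1,1)\text{ in }\fso_{2n}\\
D_6&\varpi_6&\text{any}&(6,6)\text{ in }\fso_{12}\\
E_7&\varpi_7&\text{any}&E_6\text{ in }E_7\\
G_2&\varpi_1&\text{any}&\text{a root vector in }G_2\\
B_n,\ n\geqslant2&\varpi_1&0&(2n-2,1,1)\text{ in }\fsp_{2n}\\
B_n,\ n=3,5&\varpi_n&0&(n,n)\text{ in }\fsp_{2n}\\
C_n,\ n\geqslant3&\varpi_2&0&(2n-3,2,2)\text{ in }\fso_{2n+1}\\
F_4&\varpi_4&0&C_3\text{ in }F_4\\
C_n,\ n\geqslant2&\varpi_1&1/2&(2n-2,1,1)\text{ in }\fsp_{2n}\\
C_3&\varpi_3&1/2&(3,3)\text{ in }\fsp_6
\end{array}
$$
The reductive centralizer of the nilpotent is $\fsl_2$ in every row but the second, where it is $\fgl_2$ for $n\geqslant3$ and $\fsl_3$ for $n=2$ \cite[\S13.1]{Ca}. For the $i$-th active factor, let $\beta_i$ be the root of this centralizer that is largest on $\lambda$. In every row the component of $\lambda$ is proportional to $\beta_i^\vee$.

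So we only have to check that the numbers $\beta_i(\lambda)$ coincide when there are several active factors. For $(\fso_4,\fso_3)$ this is the equality of denominators proved above. For the tensor products take $\lambda=\chi$. If the second tensor factor has even dimension, all the numbers equal $1$. If it has odd dimension, the second number is $2$. The first is also $2$, because the level $1/2$ doubles the coroot.
\end{proof}

\begin{theorem}\label{refl}
The group $W_M$ is generated by reflections, and its reflections are exactly those in the walls of type {\rm (R)}. The little Weyl group of the local model at any $y\in\hY$ is the stabilizer of $\psi(y)$ in $W_M$.
\end{theorem}
\begin{proof}
Let $W^0\subset W_M$ be the normal subgroup generated by the reflections in the walls of type (R). Suppose that $w\in W_M$, $w\neq1$, fixes a divisor of $\hM$ pointwise. By Theorem \ref{losev}(ii), $w$ is the reflection in a wall $\fb$, and the divisor dominates $\fb$. The divisor is $G$-stable, so it contains a closed orbit over a general point of $\fb$. The corresponding local model $M'$ has $G'=G_\fb$ and $w\in W_{M'}$.

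Assume that $\fb$ has type (U). By Proposition \ref{irred}, general points of $\psi^{-1}(\fb)\subset\hY$ come arbitrarily close to the chosen point. So $M'$ contains a point fixed by $[G',G']$, with tangent space as described in (U). Hence $H'\supset[G',G']$ and $e'=0$, and as a $[G',G']$-module $V'$ has the form given in (U), up to a trivial summand. As in Case 3, $\psi'$ is then single-valued on $M'$, and $W_{M'}=1$. This contradiction shows that $w\in W^0$.

By purity of the branch locus, $\hM/W^0\to M$ is \'etale. It has one point over $o$, so $W^0=W_M$. Every reflection of $W^0$ is conjugate to one of the generators, which proves the first assertion.

Let $s$ be the reflection in a wall $\fb$ of type (R). The image of $\hM^s$ in $\hY$ is closed and contains the general points of the irreducible set $\psi^{-1}(\fb)$. Hence $s$ fixes every closed orbit over $\fb$ pointwise. The stabilizer of $\psi(y)$ is generated by reflections, so Lemma \ref{local} gives the second assertion.
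\end{proof}

\section{Pairs of walls}

Fix a chamber of $W_M$ in the real form of $\fa$. Each of its walls has type (R). Let $\Sigma\subset\fa^*$ be the set of the corresponding functions $\sigma$, with signs chosen to be positive on the chamber. For distinct $\sigma,\tau\in\Sigma$, the number $\tau(\sigma^\vee)$ is a nonpositive integer.

\begin{theorem}\label{pair}
If $\sigma,\tau\in\Sigma$ are distinct, then $\fr$ has no root of weight $\sigma-\tau$.
\end{theorem}
\begin{proof}
Suppose that $\theta$ is such a root. Let $s,t$ be the reflections corresponding to $\sigma,\tau$.

{\bf Step 1.} Put $\ff=\ker\sigma\cap\ker\tau$. Replace $M$ by a transverse model along $\ff$, and replace $G$, $\check\fg$, $\fr$ by the centralizers of $\ff$. By \eqref{trans} and Theorem \ref{refl}, we now have $\hY=\fa$ and $W_M=\langle s,t\rangle$, and $\ff$ is central and orthogonal to $\fh$.

The wall $\fb=\ker(\sigma-\tau)$ meets the interior of the chamber, so it has type (U) with $\dim R=2$. Thus $G_\fb=LS$, where $S\cong SL_2$ is normal in $G_\fb$ and corresponds to a root $\gamma\in\fc$ with $n_\gamma=1$. Choosing the sign of $\gamma$, we have $\theta=\gamma^\vee$ and $\theta^\vee=\gamma$. No other root of $\fr$ has weight $\sigma-\tau$.

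{\bf Step 2.} We describe the configuration of roots. Let $\beta_i$ and $\beta'_j$ be the roots of $\fr$ of weights $\sigma$ and $\tau$. Put $a=-\tau(\sigma^\vee)$ and $p_i=\theta(\beta_i^\vee)$, so that $\sum p_i=2+a$. Let $I$ be the set of those $i$ for which $\beta_i-\theta$ is a root. It contains every $i$ with $p_i>0$. Number the roots so that $\beta_i'=\beta_i-\theta$ for $i\in I$.

Let $i\in I$ and $j\notin I$. Then $(\beta_j,\beta'_i)=-(\beta_j,\theta)\geqslant0$. If this number were positive, $\beta_j-\beta_i'$ would be a root of weight $\sigma-\tau$. It would then equal $\theta$, contrary to $j\notin I$. So $\beta_j$ is strongly orthogonal to $\theta$. In the same way, $\beta'_j$ is strongly orthogonal to $\theta$ for $j\notin I$.

We claim that $\beta_i(\gamma)=1$ for all $i\in I$. If $|I|=1$, this follows from $p_i\geqslant2$. For distinct $i,j\in I$, the equality $(\beta_i',\beta_j')=0$ reads $\beta_i(\gamma)+\beta_j(\gamma)=2$, which settles the case $|I|=3$. If $I=\{i,j\}$ and $\beta_i(\gamma)\geqslant2$, then $p_i=1$ and $p_j\leqslant0$, which contradicts $p_i+p_j\geqslant2$. This proves the claim, and so $\beta_i'=s_\theta\beta_i$ for $i\in I$.

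Put $x=\sum_{I}\beta_i^\vee$ and $x'=\sum_{I}\beta_i'^\vee$, and write $\sigma^\vee=x+z$, $\tau^\vee=x'+z'$. The roots $\theta$ and $\beta_i$ ($i\in I$) vanish on $z$ and $z'$. We extend $s$ to $\fc$ as $\prod s_{\beta_i}$. Then $\gamma'=s\gamma$ is a root of $G$, and
\begin{equation}\label{conf}
x'=s_\theta x=x-(2+a)\gamma,\qquad \gamma'=\gamma-x .
\end{equation}
For $i\in I$ we get $\sigma(\tau^\vee)=\beta_i(x')=-a$. Hence $a^2<4$, so $a$ is $0$ or $1$.

The element $b=\sigma^\vee+\tau^\vee$ has trivial stabilizer in $W_M$, and $\fb=\ff\oplus\C b$. Dilations and translations of $U$ along $\ff$ act transitively on $\fb\setminus\ff$. So the local model at $b\in\hY$ is the one described in (U). Let $m$ be the corresponding point, with $\mu(m)=b$. As an $S$-module,
\begin{equation}\label{tang}
T_mM=\fg/\fg_\fb\ \oplus\ \C^2\otimes F\ \oplus\ (\text{a trivial module}),\qquad\dim F=2 .
\end{equation}
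Near $m$ we regard $\psi$ as an analytic function on $M$ with $\psi(m)=b$. In the local model, $\gamma^\vee\circ\psi$ is a nonzero multiple of the determinant on $\C^2\otimes F$. Replacing $(H,e,V)$ by a conjugate triple, we assume that $m=[1*u]$, so that $G_m\subset H$.

{\bf Step 3.} Suppose that $a=0$. Then $w=st$ acts by $-1$ on $\fa/\ff$, and $wb=-b$. Let $G_1$ be the simple factor of $G$ containing $S$, and put $2N=\dim\Hom_S(\C^2,\fg)$.

\begin{lemma}\label{even}
The group $G_1$ is not of type $G_2$, its level is $0$, and $N$ is even.
\end{lemma}
\begin{proof}
The roots $\theta$ and $s\theta$ of $\check\fg_1$ have equal length, and their root vectors lie in $\fr$. The weights of $\theta\pm s\theta$ would be $-2\tau$ and $2\sigma$, which do not occur in $\fr$. So the two roots are strongly orthogonal. This excludes $G_2$, and it shows that $\theta$ is long unless $\check\fg_1$ is symplectic.

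Suppose that $\check\fg_1=\fsl_{2n+1}$, or that $\check\fg_1=\fsp_{2n}$ with $\theta$ short. Write $\theta=\varepsilon_1-\varepsilon_2$. By \eqref{conf}, $b=-2\gamma'+z+z'$. So $b$ lies in the derived algebra of the centralizer of the root subalgebra $\fsl_2$ of $\theta$. On the $1$-eigenspace of $\gamma$ in the defining module, this centralizer acts through $\fgl_1$ or $\fso_2$. Hence $\varepsilon_1(b)=\varepsilon_2(b)=0$.

In the symplectic case the root $2\varepsilon_1$ then vanishes on $\fb$. In the linear case the spectrum of $b$ is symmetric, so its kernel has odd dimension, and a root $\varepsilon_1-\varepsilon_j$ with $j>2$ vanishes on $\fb$. Both conclusions contradict the normality of $S$ in $G_\fb$.

Thus $\theta$ is long and $G_1$ is not of type $A_{2n}$. Recall that $\kappa(\gamma^\vee)\in\Z$. If $\gamma$ is long, the level is $0$, and $G_1$ is simply laced because $\gamma^\vee$ is long too. Then $N+2$ is the Coxeter number, which is even. If $\gamma$ is short, the level is $0$ or $1/2$, and in the second case $\theta$ would be short. For a short root of $B_n$, $C_n$, $F_4$ we have $N=0$, $2n-4$, $4$ respectively.
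\end{proof}

The dilation by $\sqrt{-1}$ takes $m$ to the closed orbit over $-b=wb$, which is $Gm$. So there is $g\in G$ such that the map $\phi(p)=g(\sqrt{-1}\cdot p)$ fixes $m$. Since $\Ad(g)b=-b$, the element $g$ normalizes $G_\fb$. It also normalizes $S$, the only simple factor of $G_\fb$ that does not act on the symplectic normal space through a Weil module. Multiplying $g$ by an element of $S$, we may assume that $g$ centralizes $S$. Then $d\phi$ acts on the space
$$\mathcal F=\Hom_S(\C^2,T_mM),\qquad\dim\mathcal F=2N+2 .$$
We compute its determinant in two ways.

The subspace $\Hom_S(\C^2,\fg m)=\Hom_S(\C^2,\fg)$ carries a symplectic form preserved by $\Ad(g)$, so it contributes $1$. The quotient is $F$. Near $m$ we have $\psi\circ\phi=-w\psi$, so $\phi$ preserves the function $\gamma^\vee\circ\psi$. It therefore preserves the Hessian of this function, which is the determinant on $\C^2\otimes F$. So $F$ contributes $1$ as well, and $\det_{\mathcal F}d\phi=1$.

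On the other hand, by \eqref{dil} the equality $\phi(m)=m$ implies that $k=g\,(\sqrt{-1})^{h}$ lies in $H$. This element centralizes $S$, and
$$\phi[g'*u']=[gg'g^{-1}*k(\sqrt{-1}\circ u')].$$
Identify $T_mM$ with $E=\fg/\fh\oplus U=T_oM$. Then $d\phi=k\,\rho(\sqrt{-1})$, where $\rho(c)$ is the differential at $o$ of the map $p\mapsto c^{-h}(c\cdot p)$, $c\in\C^\times$. The form $\omega_o$ makes $\mathcal F$ an orthogonal space, and $\rho(c)$ multiplies its form by $c^2$. Hence $\det_{\mathcal F}\rho(c)=c^{2N+2}$, and
$$\det\nolimits_{\mathcal F}k=(-1)^{N+1}=-1 .$$
This contradicts the next lemma, so $a\neq0$.

\begin{lemma}
Every $k\in Z_H(S)$ has determinant $1$ on $\mathcal F$.
\end{lemma}
\begin{proof}
We may assume that $k$ is semisimple. The centralizer of $\gamma^\vee(\C^\times)$ in $H$ is connected, so $k$ and $\gamma^\vee(\C^\times)$ lie in a maximal torus $T_H$ of $H$. For a cocharacter $\eta$ of $T_H$ put $B(\eta)=\frac12\sum\langle\nu,\eta\rangle\nu$, where $\nu$ runs over the weights of $E$.

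By \eqref{tang} and Lemma \ref{even}, the simple $S$-submodules of $E$ have dimension at most $3$. So $B(\gamma^\vee)$ is the character $\det E_1\cdot(\det E_2)^2$, where $E_j$ is the $j$-eigenspace of $\gamma^\vee$. As $Z_H(S)$-modules, $E_1\cong\mathcal F$ and $E_2$ is symplectic. Thus the value of $B(\gamma^\vee)$ at $k$ is $\det_{\mathcal F}k$.

The normal closure of $S$ in $Z_H(k)^\circ$ is semisimple and lies in $G_1$. Since $S$ is simply connected, $\gamma^\vee$ is an integral combination of the coroots $\alpha^\vee$ of this closure. For each of them $\alpha(k)=1$ and $B(\alpha^\vee)=\frac12\ind_\alpha(E)\,\alpha$, where the index is taken for the root subgroup $SL_2$ of $\alpha$. This index is even, because $G_1$ has level $0$. Hence $B(\gamma^\vee)$ is trivial at $k$.
\end{proof}

{\bf Step 4.} Suppose that $a=1$. We first reduce to a group of rank two. By \eqref{conf}, the roots $\gamma$ and $\gamma'$ make an angle of $120^\circ$ and span the plane $\Pi=\langle x,x'\rangle$. Put
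$$\fe=\fa+\Pi=\Pi\oplus(\langle z,z'\rangle+\ff),$$
where the sum is orthogonal. Let $T_1\subset T$ be the subtorus annihilated by $\Xi(T)\cap\fe$. The root system of $Z_G(T_1)$ is $\Delta\cap\fe$.

The element $\varrho=s_\theta\prod_{I}s_{\beta_i}$ preserves $\Delta\cap\fe$. It rotates $\Pi$ by $60^\circ$ and fixes the orthocomplement of $\Pi$ in $\fe$. Suppose a root $\eta\in\Delta\cap\fe$ has a nonzero projection $\eta_1$ to $\Pi$. Then $\eta$ and $\varrho\eta$ are distinct roots of equal length, so $|\eta|\leqslant|\eta-\varrho\eta|=|\eta_1|$, and $\eta\in\Pi$. Hence $\Delta\cap\Pi$ is the root system of a simple factor $K\supset S$ of $Z_G(T_1)$, of type $A_2$ or $G_2$.

The roots $\beta_i$ with $i\in I$ coincide on $\fe$. So on $\fe$ we have $\gamma^\vee-\gamma'^\vee=\sum p_i\beta_i=3\beta_i$. Since $\beta_i$ is the restriction of some $n_\alpha\alpha^\vee$, we conclude that
\begin{equation}\label{three}
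\langle\nu,\gamma^\vee-\gamma'^\vee\rangle\in3\Z\qquad\text{for all }\nu\in\Xi(T)\cap\fe .
\end{equation}
In type $G_2$ this forces $\gamma$ to be short. In type $A_2$ it says that the center of $K$ lies in $T_1$.

By (U), the torus $T_1$ fixes $m$ and acts trivially on $\C^2\otimes F$. Let $M_1$ be the component of $M^{T_1}$ through $m$. It is a smooth affine Hamiltonian $K$-variety. It contains $o$, because $ST_1$ fixes the line $\C u$ pointwise. By \eqref{tang}, up to trivial $S$-modules,
\begin{equation}\label{tang1}
T_oM_1\cong\fk/\fs\oplus\C^2\oplus\C^2 .
\end{equation}
The orbit $Z_G(T_1)o$ is a component of $(G/H)^{T_1}$, so it is closed, and therefore $Ko$ is closed. The moment map of $K$ is nilpotent at $o$. Theorem \ref{losev}(iii) describes $M_1$ near $o$ by a model $M_K(H_1,e_1,V_1)$ with $S\subset H_1$, and
\begin{equation}\label{tang2}
T_oM_1=\fk/\fh_1\oplus(\fk^{f_1}\cap\fh_1^\perp)\oplus V_1 .
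\end{equation}

{\bf Step 5.} We show that no such model exists.

Let $K$ be of type $G_2$. Then $\fk=\fs\oplus\fs'\oplus(S^3\C^2\otimes\C^2)$, where $\fs'$ is the centralizer of $\fs$. Either $\fh_1=\fk$ or $\fh_1\subset\fs\oplus\fs'$. In the first case $T_oM_1$ is a nontrivial $\fk$-module, so it has the short root $\gamma$ as a weight. But $\gamma^\vee$ has no eigenvalue $2$ on \eqref{tang1}. In the second case, since $f_1\in\fs'$, the module \eqref{tang2} contains at least three copies of $S^3\C^2$, while \eqref{tang1} contains two.

Let $K$ be of type $A_2$. Then \eqref{tang1} consists of four copies of $\C^2$. If $\fh_1=\fk$, then $T_oM_1$ contains a three-dimensional simple $\fk$-module. This is impossible, since the center of $K$ lies in $T_1$ and acts trivially on $M_1$. So $\fh_1\subset\fgl_2$ and $e_1=0$. The model then contains the space of block matrices
$$\begin{pmatrix}0&p\\ q&0\end{pmatrix}\in\fh_1^\perp,\qquad p\in\C^2,\ q\in(\C^2)^*,$$
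on which the moment map is the inclusion into $\fk$. The discriminant of such a matrix is $4(qp)^3$, which is not the square of an analytic function near $0$.

However, the discriminant of the moment map of $K$ is a square on $M_1$. Indeed, the three coroots $\gamma^\vee$, $\gamma'^\vee$, $-\gamma^\vee-\gamma'^\vee$ of $K$ restrict to $\fa$ as
$$\sigma-\tau,\qquad-2\sigma-\tau,\qquad\sigma+2\tau .$$
These functions form a $W_M$-orbit, so their product defines a regular function $D$ on $M$. Near $m$, every point of $M_1$ is $Z_G(T_1)$-conjugate to a point at which $\mu$ lies in $\ft+\fs$ and $\mu_s$ is $S$-conjugate to the value of $\psi$. Hence the discriminant equals $D^2$ near $m$, and so on all of $M_1$. This contradiction proves the theorem.
\end{proof}

\section{The dual group}

We can now prove the main result.

\begin{theorem}\label{main}
Let $M=M_G(H,e,V)$ be a model variety with connected $H$, and let $\kappa$ be any level that cancels its anomaly. Then there is a connected reductive subgroup $\check G_M\subset\check G$ with the following properties.
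\begin{itemize}
\item[(i)] The space $\fa$ is a Cartan subalgebra of $\check\fg_M$, and the Weyl group of $\check G_M$ is $W_M$.
\item[(ii)] The group $\check G_M$ commutes with the Arthur $SL_2$.
\item[(iii)] If $\sigma$ is a root of $\check G_M$, then $\fr$ has no root of weight $2\sigma$.
\end{itemize}
Any two such subgroups are conjugate under the connected center of $\check L$. The dual group of the local model at a point $y\in\hY$ is the Levi subgroup of $\check G_M$ centralizing $\psi(y)$.
\end{theorem}
\begin{proof}
For $\sigma\in\Sigma$, choose $\fsl_2$-triples $(e_{\beta_i},\beta_i^\vee,f_{\beta_i})$ in $\fr$ for the roots $\beta_i$ of weight $\sigma$. Put $e_\sigma=\sum e_{\beta_i}$ and $f_\sigma=\sum f_{\beta_i}$. By Proposition \ref{wall} and Theorem \ref{pair}, for $\xi\in\fa$ and $\tau\neq\sigma$ we have
$$[\xi,e_\sigma]=\sigma(\xi)e_\sigma,\quad[\xi,f_\sigma]=-\sigma(\xi)f_\sigma,\quad[e_\sigma,f_\sigma]=\sigma^\vee\in\fa,\quad[e_\sigma,f_\tau]=0 .$$
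Thus $e_\tau$ is a lowest vector and $f_\tau$ is a highest vector for the triple of $\sigma$. Since $\fr$ is finite-dimensional, the Serre relations hold.

The maps $\xi\mapsto\xi-\sigma(\xi)\sigma^\vee$ are the simple reflections of $W_M$. So $(\tau(\sigma^\vee))$ is a Cartan matrix of finite type, and by Theorem \ref{refl} its Weyl group is $W_M$. By Serre's theorem, $\fa$ and the elements $e_\sigma,f_\sigma$ generate a reductive subalgebra $\check\fg_M\subset\fr$ with Cartan subalgebra $\fa$ and simple roots $\Sigma$. It is algebraic because $\fa$ is rational. This gives (i) and (ii). Property (iii) holds for the simple roots by (R), and hence for all roots.

Consider another subgroup satisfying (i)--(iii). By (R) and (iii) it also has $\Sigma$ as a system of simple roots. Its generators are therefore of the form $\sum c_\beta e_\beta$ and $\sum c_\beta^{-1}f_\beta$, with all $c_\beta\neq0$. The roots $\beta$ of $\fr$ whose weights lie in $\Sigma$ are positive on the chamber. By (R) and Theorem \ref{pair}, the difference of two of them is never a root. So they make pairwise non-acute angles and are linearly independent. Hence some element of the torus $Z(\check L)^\circ$ takes the values $c_\beta$ on them, and this element conjugates one subgroup into the other.

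The last assertion follows from uniqueness and Theorem \ref{refl}.
\end{proof}

Combining this with Theorem \ref{losev}(i) and Chevalley's restriction theorem, we obtain the following.

\begin{corollary}
The integral closure of $\mu^*\C[\fg]^G$ in $\C[M]^G$ is isomorphic to $\C[\check\fg_M]^{\check G_M}$. The Stein factorization of the invariant moment map is
$$M\longrightarrow\check\fg_M\quo\check G_M\longrightarrow\check\fg\quo\check G=\fg^*\quo G .$$
\end{corollary}

\begin{remark}
By Theorem \ref{losev}(iii), Theorem \ref{main} attaches a dual group to every closed orbit of every smooth affine Hamiltonian $G$-variety whose anomaly is cancelled by $\kappa$. For a model with disconnected $H$, it applies to the finite \'etale covering $M_G(H^\circ,e,V)$.
\end{remark}

\begin{remark}
Let $G=Sp_{2n}$ act on $M=\C^{2n}\otimes\C^{2k+1}$, where $1\leqslant k\leqslant n$. This variety is anomalous and is not multiplicity free. The level is $1/2$, and $\check G=Sp_{2n}$. Here $\check G_M=Sp_{2k}$, and the Arthur $SL_2$ is principal in $Sp_{2n-2k}$. This is the homomorphism familiar from the theta correspondence.
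\end{remark}

\begin{remark}\label{sharp}
The condition on the anomaly is needed both in Section 3 and in Section 4.

Let $G=SL_2\times SO_3$ and $M=\C^2\otimes\C^3$. Then $W_M$ has order two, and $\fa$ is spanned by a weight on which the two coroots take the values $1$ and $2$. In the Langlands dual algebra this line is not the Cartan subalgebra of any $\fsl_2$. At the level $(1/2,0)$ the dual group is the diagonal.

Let $G=Sp_4$ and $M=\C^4\oplus\C^5\oplus\C^5$. Take the point $v+v^-$ in the last two summands. It lies over the wall of a short root, and its symplectic normal space is $\C^2\oplus\C^2$ up to a trivial module. So $\fa=\ft^*$, and this wall has type (U). The wall of a long root has type (R), because $M$ has index $5$ for that root, whereas (U) would require index $4$. Thus $W_M$ is generated by the reflections in the long roots. The corresponding coroots do not form a closed subsystem, so $\fso_5$ has no reductive subalgebra of maximal rank with this Weyl group. At the level $1/2$ the dual group is $SL_2\times SL_2\subset Sp_4$.
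\end{remark}

\end{document}
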